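\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\rec}{\operatorname{rec}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\slope}{\operatorname{sl}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cT{{\mathcal T}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exmpl}[equation]{Example}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}

\begin{document}

\title[Sweeps and flips]{Does every four-dimensional triangulation have a flip?}
\author{Claude}
\date{Autonomous unpublished manuscript}

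\begin{abstract}
We construct a triangulation of a finite set of points of $\R^{4}$ that
admits no geometric bistellar flip. In particular, the flip graph of a
four-dimensional point set can be disconnected. The triangulation is
obtained by sweeping a three-dimensional polyhedral complex around its
recession fan. As an application, we find a complete $\Q$-factorial toric
fivefold without elementary birational toric contractions.
\end{abstract}
\maketitle

\section{Introduction}

Geometric bistellar flips are the elementary modifications of a
triangulation of a finite set $A\subset\R^{d}$. They are the edges of a
graph, the \emph{flip graph} of $A$, whose vertices are the triangulations
of $A$. Flips are used in computational geometry to build and to enumerate
triangulations, and in toric geometry they describe the birational steps of
the minimal model program \cite{DRS,Reid}. In both settings, one wants to
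know whether every triangulation can be reached from every other one.

C.~Lawson proved that this is so in the plane \cite{Lawson}. In any
dimension, the regular triangulations of a set of $n$ points lie in a
single component of the flip graph, and each of them has at least $n-d-1$
flips \cite[Chapter~7]{GKZ}. Other triangulations may have far fewer.
F.~Santos constructed arbitrarily large triangulations in dimension four
with a bounded number of flips \cite{SantosFew}, then a triangulation
without flips in dimension six \cite{SantosSix}, and later point sets with
a disconnected flip graph in dimension five \cite{SantosFive}. Further
disconnected examples, of dimension at least six, appear in
\cite{SantosICM,Liu}. The connectivity question in dimensions three and
four is discussed in \cite{SantosICM,DRS}, and to our knowledge it has
remained open in both.

In this note we settle the four-dimensional case. Our main result
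(Theorem~\ref{thm:main}) is that, for every $d\ge4$, there is a
triangulation of a finite subset of $\Z^{d}$ which is an isolated vertex of
a flip graph with more than one vertex. This lowers from five to four the
dimension in which disconnected flip graphs are known, and from six to four
the one in which triangulations without flips are known.

Our construction has a parallel in the work of J.~I.~Burgos Gil and M.~Sombra \cite{BS}. They
show that a polyhedral complex with convex support spans a fan in a
halfspace, whose trace on the boundary hyperplane is the fan of recession
cones. The main step of their proof is to sweep a path along a fixed
direction, and to pass to a region where the resulting strip is cut into
parallel bands. We sweep a whole complex instead of a path, and we do so by
turning the halfspace around its boundary. The recession fan stays still,
each vertex describes a closed polygon, and on a small scale the result is
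again cut into parallel bands. The theorem of \cite{BS} is only used to
identify the objects that we sweep. The analysis of the flips is carried
out directly (Theorem~\ref{thm:sweep}).

One ingredient is due to Santos. In \cite{SantosFive}, he triangulates
the product of a complex and a segment by means of a locally acyclic
orientation of its edges, and he gives such an orientation of the graph of
the $24$-cell in which no edge can be reversed. We use this orientation.
Stacking many layers to get few flips also goes back to \cite{SantosFew}.
The prism over the $24$-cell has dimension five. If one replaces the
$24$-cell by its Schlegel diagram to save a dimension, its triangles are no
longer faces of the convex hull, and flips across them have to be excluded.
We achieve this with a closed stack, in which each vertex can run ahead of
or behind the others by much more than the thickness of a layer. The
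vertices move in zigzag, which allows the steps within a layer to be
exactly parallel.

The point sets that we obtain are not in general position, and we prove
nothing about dimension three. In the last section we translate the result
into a statement on toric varieties (Theorem~\ref{thm:toric}).

\section{Preliminaries on triangulations}

Let $A$ be a finite set that affinely spans $\R^{d}$. A
\emph{triangulation} of $A$ is a geometric simplicial complex with support
$\conv(A)$ and vertices in $A$. We identify each simplex with its set of
vertices. A \emph{circuit} is a minimal affinely dependent subset
$Z\subset A$. It carries an affine dependence which is unique up to a
scalar, and the signs of its coefficients give a partition
$Z=Z^{+}\sqcup Z^{-}$, unique up to exchanging the parts.

\begin{defn}\label{def:flip}
A triangulation has a \emph{flip} on $(Z^{+},Z^{-})$ if the sets
$Z\setminus\{z\}$, for $z\in Z^{+}$, are faces of it and all have the same
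link. The flip replaces the joins of these faces with their link by the
joins of the sets $Z\setminus\{z\}$, for $z\in Z^{-}$, with that link.
\end{defn}

This is the usual notion \cite{GKZ,DRS}. It includes flips on circuits of
lower dimension, and flips that insert or delete a vertex.

A \emph{wall} is a common facet of two $d$-simplices. Their $d+2$ vertices
satisfy a unique affine dependence, up to a scalar. The simplices lie on
opposite sides of the wall if and only if the two vertices outside the wall
have coefficients of the same sign. We then take this sign to be positive,
and we call the resulting pair $(Z^{+},Z^{-})$ the \emph{circuit of the
wall}.

\begin{lem}\label{lem:wall}
If a triangulation uses all the points of $A$, then each of its flips is on
the circuit of a wall.
\end{lem}

\begin{proof}
If $Z^{+}$ were a single point, it would lie in the relative interior of
the face $Z^{-}$ and would not be a vertex. So there are $z\ne z'$ in
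$Z^{+}$. Let $\rho$ be a maximal face of the common link. Then
$(Z\setminus\{z\})\cup\rho$ and $(Z\setminus\{z'\})\cup\rho$ are
$d$-simplices that meet in a wall with circuit $(Z^{+},Z^{-})$.
\end{proof}

We will recognize triangulations with the following standard criterion.

\begin{lem}[{\cite[\S~4.5]{DRS}}]\label{lem:criterion}
Consider a set of $d$-simplices with vertices in $A$. Suppose that each of
their facets that is not contained in the boundary of $\conv(A)$ is a facet
of exactly two of them, lying on opposite sides. Suppose also that some
non-empty open set is covered exactly once. Then these simplices and their
faces form a triangulation of $A$.
\end{lem}

We now describe the complexes to be swept. Write $\|y\|=|y_{1}|+|y_{2}|$
for $y\in\R^{2}$, and consider the pyramid
\begin{displaymath}
\Delta=\{(r,y)\in\R\times\R^{2}\mid r\ge0,\ r+\|y\|\le4\},
\end{displaymath}
with apex $c=(4,0)$. We write $u=(r_{u},y_{u})$ for a point of $\Delta$.
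The words \emph{upward} and \emph{downward} refer to the directions $(1,0)$
and $(-1,0)$.

\begin{defn}
A \emph{page} is a triangulation $T$ of $\Delta$ with rational vertices in
which the four lateral facets are not subdivided. A vertex $u$ of $T$ is
\emph{fixed} if $r_{u}=0$, and \emph{inner} if it is neither fixed nor
equal to $c$.
\end{defn}

The projective map $(r,y)\mapsto(y/r,1/r)$ turns a page into a polyhedral
complex $\Pi$ in $\R^{3}$ whose support is a translate of a convex cone.
The vertices of $\Pi$ come from the apex and the inner vertices, and the
triangulation of the base of $\Delta$ becomes the recession fan
$\rec(\Pi)$. Conversely, let $\Pi$ be a rational complex with this support
and with unsubdivided boundary, such that the closed cones over its cells
are simplicial. By \cite[Theorem~3.4]{BS}, the closed cones over the cells
of a strongly convex polyhedral complex with convex support, together with
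their faces, form a fan. Hence $\Pi$ comes from a page.

\section{Sweeps and flips}

We place $\Delta$ in $\C\times\R^{2}=\R^{4}$ and turn it around the plane
$\{0\}\times\R^{2}$, which contains its base. To get a triangulation, the
vertices of each tetrahedron have to move one at a time. The order in which
they do so is prescribed by an orientation. We say that a ray \emph{starts
in} a tetrahedron if an initial segment of the ray, of positive length, is
contained in the closed tetrahedron.

\begin{defn}\label{def:lock}
Let $T$ be a page. An orientation of the edges that join two inner vertices
is \emph{locking} if the following conditions hold.
\begin{enumerate}
\item\label{it:order} Every tetrahedron has an inner vertex, and the arrows
order its inner vertices totally.
\item\label{it:edge} For every edge $a\to b$, there is a triangle
$\{a,f,b\}$ of $T$ with $a\to f\to b$.
\item\label{it:vertex} For every inner vertex $a$, the downward ray from
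$a$ starts in some tetrahedron having a vertex $f$ with $f\to a$, and the
upward ray from $a$ starts in some tetrahedron having a vertex $f$ with
$a\to f$.
\item\label{it:apex} If $a$ is the last inner vertex of a tetrahedron that
contains $c$, then the upward ray from the midpoint of $\{a,c\}$ starts in
some tetrahedron having a vertex $f$ with $a\to f$.
\end{enumerate}
\end{defn}

Sweeping along such an orientation leaves no flips, except possibly in the
recession fan.

\begin{thm}\label{thm:sweep}
Let $T$ be a page with a locking orientation. Suppose that $T$ has no flip
on a circuit of fixed vertices. Then there is a finite set
$A\subset\Q^{4}$, having points in the interior of $\conv(A)$, and a
triangulation $\cT$ of $A$ without flips.
\end{thm}

We first construct $A$ and $\cT$. The five vertices of two adjacent
tetrahedra of $T$ satisfy an affine dependence $\lambda$. Choose non-zero
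rational numbers $\eta_{a}$, one for each inner vertex, and set
$\eta_{u}=0$ for the other vertices, in such a way that
\begin{equation}\label{eq:generic}
\sum_{u}\lambda_{u}\eta_{u}\ne0
\end{equation}
for each of these dependences that involves an inner vertex. This excludes
only finitely many hyperplanes. Next, choose a small rational
$\varepsilon>0$ and then a number $\delta>0$ which is small with respect to
$\varepsilon$. All implied constants below depend only on $T$ and $\eta$.
Set
\begin{displaymath}
z_{u}=r_{u}+i\varepsilon\eta_{u}.
\end{displaymath}
Finally, choose points $\omega_{k}\in\Q(i)$, $k\in\Z/m$, that go once
counterclockwise around the unit circle and satisfy
$0<|\omega_{k+1}-\omega_{k}|\le\delta$. In particular, $m$ is large.

The set $A$ consists of the following points. Over a fixed vertex $u$ there
is the point $u=(0,y_{u})$ itself. Over the apex there are the $m$ points
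$c^{k}=(4\omega_{k},0)$. Over an inner vertex $a$ there are $2m$ points
$a^{j}$, $j\in\Z/2m$, determined by $a^{2k}=(\omega_{k}z_{a},y_{a})$ and
\begin{align*}
a^{2k+1}-a^{2k}&=\tfrac12(r_{a}+\varepsilon\eta_{a})
  \big((1+i)(\omega_{k+1}-\omega_{k}),0\big),\\
a^{2k+2}-a^{2k+1}&=\tfrac12(r_{a}-\varepsilon\eta_{a})
  \big((1-i)(\omega_{k+1}-\omega_{k}),0\big).
\end{align*}
These equations are compatible, because their right-hand sides add up to
$((\omega_{k+1}-\omega_{k})z_{a},0)$.

We call $(a^{2k},a^{2k+1})$, $(c^{k},c^{k+1})$ and $(a^{2k+1},a^{2k+2})$
the \emph{steps of round $k$}, and we assign to them the \emph{slopes}
$-1$, $0$ and $1$ respectively. The displacement of a step $\alpha$ of
round $k$ is $\ell_{\alpha}(v_{\alpha},0)$, where
\begin{displaymath}
v_{\alpha}=(1-i\slope(\alpha))
\frac{\omega_{k+1}-\omega_{k}}{|\omega_{k+1}-\omega_{k}|},
\qquad 0<\ell_{\alpha}=O(\delta).
\end{displaymath}
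Thus steps with the same round and slope are exactly parallel. When working
with rounds $k-1$ and $k$, we rotate $\C$ so that $\omega_{k}=1$. Then, for
every step $\alpha$ of these rounds and every point $p$ over $u$ that
occurs in them,
\begin{equation}\label{eq:local}
v_{\alpha}=i+\slope(\alpha)+O(\delta),\qquad p=(z_{u},y_{u})+O(\delta).
\end{equation}
In particular, the argument of the first coordinate increases along each
step, and its modulus stays close to $r_{u}$. Hence the points listed above
are distinct.

Let $\tau$ be a tetrahedron of $T$ with inner vertices
$a_{1}\to\dots\to a_{t}$. We order the steps of its vertices cyclically,
round after round. Within a round come first the steps of slope $-1$ of
$a_{1},\dots,a_{t}$, then the step of $c$ if $c\in\tau$, and then the steps
of slope $1$ of $a_{t},\dots,a_{1}$. While a vertex makes a step $\alpha$,
each other vertex $f\in\tau$ rests at a point of $A$, which we denote by
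$f(\alpha)$. If $f$ is inner, then
\begin{equation}\label{eq:position}
f(\alpha)=
\begin{cases}
f^{2k+1}&\text{if }\alpha=(a^{2k},a^{2k+1})\text{ and }f\to a,\\
f^{2k}&\text{if }\alpha=(a^{2k},a^{2k+1})\text{ and }a\to f,\\
f^{2k+1}&\text{if }\alpha=(c^{k},c^{k+1}),\\
f^{2k+1}&\text{if }\alpha=(a^{2k+1},a^{2k+2})\text{ and }f\to a,\\
f^{2k+2}&\text{if }\alpha=(a^{2k+1},a^{2k+2})\text{ and }a\to f.
\end{cases}
\end{equation}
The apex rests at $c^{k}$ or $c^{k+1}$ according to the slope of $\alpha$,
and a fixed vertex never moves. So $f(\alpha)$ does not depend on $\tau$.
For a step $\alpha=(a^{-},a^{+})$ of a vertex $a\in\tau$, inner or not, we
set
\begin{displaymath}
[\tau,\alpha]=\{a^{-},a^{+}\}\cup\{f(\alpha)\mid f\in\tau\setminus\{a\}\}.
\end{displaymath}
Let $\cT$ be the abstract simplicial complex generated by these sets. The
condition in Definition~\ref{def:flip} makes sense for $\cT$ before we know
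that it is a triangulation. Every face of $\cT$ lies over a face of $T$ and
contains at most one step.

By \eqref{eq:local}, the projection onto $\R\times\R^{2}$ along
$(v_{\alpha},0)$ sends $[\tau,\alpha]$ to a perturbation of $\tau$ of size
$O(\varepsilon+\delta)$. Hence $[\tau,\alpha]$ is affinely independent. Its
facets are of two kinds.
\begin{itemize}
\item A \emph{lateral} facet omits a point $f(\alpha)$. If the triangle
$\tau\setminus\{f\}$ belongs to a second tetrahedron $\tau'$, this facet
lies exactly in $[\tau,\alpha]$ and $[\tau',\alpha]$. Otherwise the
triangle is a lateral facet of $\Delta$.
\item A \emph{transversal} facet omits $a^{-}$ or $a^{+}$. It records the
positions of the vertices of $\tau$ between two consecutive steps. These
positions do not recur during the cycle, since every non-fixed vertex moves
in every round. So the facet lies exactly in the simplices over $\tau$
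given by these two steps.
\end{itemize}
We treat the two kinds of walls in separate lemmas, under the hypotheses of
Theorem~\ref{thm:sweep}.

\begin{lem}\label{lem:lateral}
Let $\tau,\tau'$ be adjacent tetrahedra and $\alpha=(a^{-},a^{+})$ a step
of a common vertex $a$. Then $[\tau,\alpha]$ and $[\tau',\alpha]$ lie on
opposite sides of their wall, and $\cT$ has no flip on its circuit.
\end{lem}

\begin{proof}
Let $\lambda$ be the dependence of $\tau\cup\tau'$, positive on the two
vertices outside $\tau\cap\tau'$.

Suppose first that $\lambda$ involves no inner vertex. Since
$\sum\lambda_{u}r_{u}=0$, it involves only fixed vertices, and so it is
also the dependence of $[\tau,\alpha]\cup[\tau',\alpha]$. This gives the
first statement. The link in $\cT$ of a face made of fixed vertices
projects onto its link in $T$. Hence a flip of $\cT$ on this circuit would
be a flip of $T$, which is excluded.

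Suppose now that $\lambda$ involves an inner vertex. Set $p_{a}=a^{-}$ and
$p_{u}=u(\alpha)$ for the other four vertices. The projections of these
points along $(v_{\alpha},0)$ satisfy an affine dependence
$\lambda'=\lambda+O(\varepsilon+\delta)$. Therefore
\begin{equation}\label{eq:lateral}
\sum_{u}\lambda'_{u}p_{u}=L\,(v_{\alpha},0)
=\frac{L}{\ell_{\alpha}}(a^{+}-a^{-})
\end{equation}
for some $L\in\R$. Taking the imaginary part of the first coordinate, we
get
\begin{displaymath}
L\,\Im(v_{\alpha})=\varepsilon\sum_{u}\lambda_{u}\eta_{u}
+O(\varepsilon^{2}+\delta).
\end{displaymath}
By \eqref{eq:generic}, the number $|L|/\ell_{\alpha}$ is at least a
positive constant times $\varepsilon/\delta$, and so it exceeds
$|\lambda'_{a}|$.

Equation \eqref{eq:lateral} is the dependence of the six points. For
$u\ne a$ with $\lambda_{u}\ne0$, the coefficient of $p_{u}$ has the sign of
$\lambda_{u}$, which gives the first statement. The coefficients of $a^{-}$
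and $a^{+}$ are $\lambda'_{a}+L/\ell_{\alpha}$ and $-L/\ell_{\alpha}$. They
have opposite signs, so one of these points, say $p$, is in $Z^{+}$ and the
other is in $Z^{-}$. The set $Z\setminus\{p\}$ has a point over every
vertex in the support of $\lambda$. This support is affinely dependent,
hence it is not a face of $T$. Thus $Z\setminus\{p\}$ is not a face of
$\cT$.
\end{proof}

\begin{lem}\label{lem:transversal}
Let $\alpha,\beta$ be consecutive steps of a tetrahedron $\tau$. Then
$[\tau,\alpha]$ and $[\tau,\beta]$ lie on opposite sides of their wall, and
$\cT$ has no flip on its circuit.
\end{lem}

\begin{proof}
Write $\alpha=(a^{-},a^{+})$ for the earlier step, $\beta=(b^{-},b^{+})$
for the later one, and $E=\{a,b\}\subset\tau$. Set
$\theta=\slope(\beta)-\slope(\alpha)$. There are four possibilities.
\begin{itemize}
\item[(a)] The vertices $a\ne b$ are inner, the steps have the same round,
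and $\theta=0$.
\item[(b)] The vertex $a=b$ is the first inner vertex of $\tau$, the steps
belong to consecutive rounds, and $\theta=-2$.
\item[(c)] The vertex $a=b$ is the last inner vertex of $\tau$, the steps
have the same round, and $\theta=2$.
\item[(d)] The set $E$ consists of $c$ and the last inner vertex of $\tau$,
the steps have the same round, and $\the t a=1$.
\end{itemize}

Let $p_{u}$, $u\in\tau$, be the vertices of the wall, so that
$p_{a}=a^{+}$ and $p_{b}=b^{-}$. Define real numbers $\kappa_{u}$ by
\begin{displaymath}
\sum_{u\in\tau}\kappa_{u}=0,\qquad
\sum_{u\in\tau}\kappa_{u}(r_{u},y_{u})=(\theta,0).
\end{displaymath}
The second coordinate of $p_{u}$ is exactly $y_{u}$. Hence
$\sum\kappa_{u}p_{u}=(w,0)$, with $w=\theta+O(\varepsilon+\delta)$. We
claim that $w=\mu'v_{\beta}-\mu v_{\alpha}$ for some real numbers
$\mu,\mu'$ close to $1$. In case (a), we have $\kappa=0$, $w=0$ and
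$v_{\alpha}=v_{\beta}$, and we take $\mu=\mu'=1$. In the other cases the
claim follows from \eqref{eq:local}, since $i+\slope(\alpha)$ and
$i+\slope(\beta)$ form a real basis of $\C$ and their difference is
$\theta$. We obtain the affine dependence
\begin{displaymath}
\frac{\mu}{\ell_{\alpha}}(a^{-}-p_{a})
+\frac{\mu'}{\ell_{\beta}}(b^{+}-p_{b})
-\sum_{u\in\tau}\kappa_{u}p_{u}=0.
\end{displaymath}
The coefficients of $a^{-}$ and $b^{+}$ are positive, which gives the first
statement. Those of $p_{a}$ and $p_{b}$ are negative, since $\delta$ is
small.

If $\kappa_{u}<0$ for some $u\notin E$, then $p_{u}\in Z^{+}$. The set
$Z\setminus\{p_{u}\}$ contains two steps, so it is not a face and there is
no flip. We may thus suppose that $\kappa_{u}\ge0$ for all $u\notin E$. Set
$F=E\cup\{u\mid\kappa_{u}>0\}$. Then
\begin{displaymath}
Z^{+}=\{a^{-},b^{+}\},\qquad Z^{-}=\{p_{u}\mid u\in F\}.
\end{displaymath}
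In case (a) we have $F=E$. In the other cases, the ray from the barycenter
of $E$ with direction $(\theta,0)$ enters the relative interior of $F$.
Hence any tetrahedron in which this ray starts contains $F$.

We claim that there is a tetrahedron $\tau'\supset F$ with an inner vertex
$f\notin E$ such that
\begin{equation}\label{eq:moves}
f(\alpha)\ne f(\beta).
\end{equation}
In case (a), apply Definition~\ref{def:lock}\eqref{it:edge} to the edge
$E$. In case (b), use the downward ray in
Definition~\ref{def:lock}\eqref{it:vertex}, and in case (c) use the upward
one. In case (d), use Definition~\ref{def:lock}\eqref{it:apex}. By
\eqref{eq:position}, the indices of $f(\alpha)$ and $f(\beta)$ differ by
one in cases (a) and (d), and by two in cases (b) and (c). This proves the
claim.

By \eqref{eq:moves}, $f\notin\tau$. The simplex $[\tau',\alpha]$ contains
$Z\setminus\{b^{+}\}$ and $f(\alpha)$, so $f(\alpha)$ is in the link of
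$Z\setminus\{b^{+}\}$. On the other hand, a face containing
$Z\setminus\{a^{-}\}$ contains the step $\beta$, and the only point over
$f$ that it can contain is $f(\beta)$. Therefore the two links are
different.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sweep}]
Let $x_{l}$, $l\in\Z/4$, be the corners of the base of $\Delta$ in cyclic
order, and let $P$ be the convex hull of the $x_{l}$ and the $c^{k}$. It is
the free sum of two polygons containing the origin in their interior. So
its facets are the tetrahedra
\begin{equation}\label{eq:facets}
\{c^{k},c^{k+1},x_{l},x_{l+1}\}.
\end{equation}
Every vertex $u$ of $T$ other than $c$ and the $x_{l}$ satisfies
$r_{u}+\|y_{u}\|<4$. Since $\varepsilon$ and $\delta$ are small, the points
over it are interior to $P$. Thus $P=\conv(A)$, and $A$ has interior
points.

The facets of simplices of $\cT$ that lie over a lateral facet of $\Delta$
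are precisely the tetrahedra \eqref{eq:facets}, and each of them belongs to
exactly one $4$-simplex. By Lemmas~\ref{lem:lateral}
and~\ref{lem:transversal}, any other facet is shared by two simplices lying
on opposite sides. A simplex containing a relative interior point of
\eqref{eq:facets} has these four points as vertices. Hence the points of
$P$ near such a point are covered exactly once. By
Lemma~\ref{lem:criterion}, $\cT$ is a triangulation of $A$.

It uses all the points of $A$. By Lemmas~\ref{lem:wall}, \ref{lem:lateral}
and~\ref{lem:transversal}, it has no flips.
\end{proof}

It remains to find a page to which the theorem applies. We begin by
recalling Santos' orientation of the $24$-cell \cite{SantosFive}, in a form
that suits our purposes.

\begin{exmpl}\label{ex:cell}
Let $G$ be the group formed by the $24$ unit quaternions
\begin{displaymath}
\pm1,\quad\pm\qi,\quad\pm\qj,\quad\pm\qk,\quad
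\tfrac12(\pm1\pm\qi\pm\qj\pm\qk),
\end{displaymath}
whose convex hull is the regular $24$-cell. Set $N=1+\qi$ and
$\Gamma=\{\frac12(1+\qi\pm\qj\pm\qk)\}$. The facets of the $24$-cell are
the octahedra
\begin{displaymath}
O_{g}=\conv(\{g,g\qi\}\cup g\Gamma)\subset\{x\mid\langle x,gN\rangle=1\},
\qquad g\in G.
\end{displaymath}
The vertices $g$ and $g\qi$ are opposite in $O_{g}$, and $g\Gamma$ is its
equator. We divide each $O_{g}$ into four tetrahedra around the diagonal
$\{g,g\qi\}$. The neighbors of $1$ in the $24$-cell are the elements of
$\Gamma\sqcup\Gamma^{-1}$. Hence the rules
\begin{displaymath}
g\to g\gamma\quad(\gamma\in\Gamma),\qquad g\to g\qi
\end{displaymath}
orient every edge exactly once. They are invariant under left
multiplication.

We have $\gamma^{-1}\qi\in\Gamma$ for $\gamma\in\Gamma$, and so
$\gamma\to\qi$. For $\gamma=\frac12(1+\qi+\qj+\qk)$ we have
\begin{displaymath}
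\gamma^{-1}(\gamma-\qk)=\tfrac12(1+\qi-\qj-\qk)\in\Gamma,
\end{displaymath}
and so $\gamma\to\gamma-\qk$. Conjugation by $N$ preserves the orientation
and rotates the square $\Gamma$ by a quarter turn. Therefore this square is
a directed cycle. It follows that each tetrahedron is totally ordered as
\begin{equation}\label{eq:tetra}
g\to g\gamma'\to g\gamma\to g\qi,
\end{equation}
where $\gamma'$ precedes $\gamma$ in that cycle. Moreover, the edge
$g\to g\gamma$ factors through $g\gamma'$ in a $2$-face of the $24$-cell,
and the diagonal $g\to g\qi$ factors through $g\gamma$ in a triangle
contained in $O_{g}$.
\end{exmpl}

\begin{exmpl}\label{ex:page}
Let $\xi_{l}$, $l\in\Z/4$, be the vectors $(1,0),(0,1),(-1,0),(0,-1)$.
Consider the points of $\Delta$
\begin{gather*}
o=(0,0),\qquad s=(1,0),\qquad n=(3,0),\qquad c=(4,0),\\
w_{l}=(0,\xi_{l}),\qquad e_{l}=(2,\xi_{l}),\qquad x_{l}=(0,4\xi_{l}).
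\end{gather*}
Let $O$ be the octahedron with vertices $n$, $s$ and the $e_{l}$. We
identify $O_{1}$ affinely with $O$, sending $1$ to $n$, $\qi$ to $s$, and
the directed cycle $\Gamma$ to $e_{0}\to e_{1}\to e_{2}\to e_{3}\to e_{0}$.

The point $V=\frac34N$ satisfies $\langle V,N\rangle=\frac32$ and
$\langle V,gN\rangle\le\frac34$ for $g\ne1$. So it lies beyond the facet
$O_{1}$ and beneath all the others. Projecting the other $23$ facets from
$V$ gives a Schlegel diagram in $O_{1}=O$. By Example~\ref{ex:cell}, we
obtain a rational triangulation of $O$ with $24$ vertices, $92$ tetrahedra
and oriented edges. The facets of $O$ are not subdivided.

We complete it to a triangulation $T$ of $\Delta$ by adding nine tetrahedra
for each $l$. Omitting the index $l$ and writing a prime for the index
$l+1$, they are
\begin{equation}\label{eq:shell}
\begin{array}{lll}
\{c,n,e,e'\},&\{c,e,e',x\},&\{c,e',x,x'\},\\[2pt]
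\{w,w',e,x\},&\{w',e,e',x\},&\{w',e',x,x'\},\\[2pt]
\{o,s,e,e'\},&\{o,w,w',e\},&\{o,w',e,e'\}.
\end{array}
\end{equation}
To see that this is a triangulation, subdivide the triangle $\{o,x,c\}$ by
joining $e$ to $c,n,s,o,w,x$. The map
$(r,t\xi_{l}+t'\xi_{l+1})\mapsto(r,(t+t')\xi_{l})$, for $t,t'\ge0$,
projects a quarter of $\Delta$ onto this triangle. The preimage of
$\{n,s,e\}$ is a quarter of $O$. The preimages of the other five triangles
are two tetrahedra, two pyramids over a trapezoid and one prism. The list
\eqref{eq:shell} consists of their staircase triangulations, in which $w$
is replaced by $w'$ first, then $e$ by $e'$, and then $x$ by $x'$.

Thus $T$ is a page. Its inner vertices are the $24$ vertices in $O$, and
its fixed vertices are $o$, the $w_{l}$ and the $x_{l}$.
\end{exmpl}

\begin{prop}\label{prop:page}
The orientation in Example~\ref{ex:page} is locking, and $T$ has no flip on
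a circuit of fixed vertices.
\end{prop}

\begin{proof}
The inner vertices of each tetrahedron in \eqref{eq:shell} form a non-empty
face of the boundary of $O$. Moreover, every $2$-face of the $24$-cell
appears in the Schlegel diagram. So conditions \eqref{it:order} and
\eqref{it:edge} of Definition~\ref{def:lock} follow from
Example~\ref{ex:cell}.

The last inner vertex of a tetrahedron containing $c$ is one of the
$e_{l}$. The upward rays from $e_{l}$ and from the midpoint of
$\{e_{l},c\}$ enter the triangle $\{c,e_{l},x_{l}\}$. Hence they start in
$\{c,e_{l},e_{l+1},x_{l}\}$. This proves \eqref{it:apex}, and also the
upward half of \eqref{it:vertex} at $e_{l}$. The downward ray from
$e_{l+1}$ starts in $\{o,w_{l+1},e_{l},e_{l+1}\}$, the downward ray from
$s$ starts in $\{o,s,e_{l},e_{l+1}\}$, and the upward ray from $n$ starts
in $\{c,n,e_{l},e_{l+1}\}$. In these three cases we can take $f=e_{l}$.

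The remaining rays in \eqref{it:vertex} start in tetrahedra of the Schlegel
diagram. The isometry $x\mapsto\qi\,\qj^{-1}x\,\qj$ preserves $G$,
exchanges $1$ and $\qi$, fixes $V$ and reverses all the arrows. Hence it is
enough to treat the downward rays. By \eqref{eq:tetra}, a vertex $g$ has a
predecessor in every tetrahedron of the diagram that contains it, unless
this tetrahedron comes from $O_{g}$. This settles the case $g=1$, because
$O_{1}$ is not a cell of the diagram. For $g\notin O_{1}$, we show that the
downward ray from the image of $g$ has no initial segment in the image of
$O_{g}$.

The downward direction is $D=\qi-1=\qi N$. At the point $g$, the
differential of the projection has kernel spanned by $V-g$, and it sends
$D$ to a positive multiple of itself. If there were such an initial
segment, some vector $U=D+t(V-g)$ would point from $g$ into $O_{g}$. The
function $\langle\cdot,gN\rangle$ is constant on $O_{g}$, and
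$\langle\cdot,gD\rangle$ attains its minimum on $O_{g}$ only at $g$. So we
would have
\begin{displaymath}
\langle U,gN\rangle=0,\qquad\langle U,gD\rangle>0.
\end{displaymath}
Set $g_{0}=\langle g,1\rangle$ and $g_{1}=\langle g,\qi\rangle$. Since
$\langle xN,x'N\rangle=2\langle x,x'\rangle$, we have
\begin{displaymath}
\langle U,gN\rangle=2g_{1}+t\big(\tfrac32g_{0}-1\big),\qquad
\langle U,gD\rangle=2g_{0}+t\big(1-\tfrac32g_{1}\big).
\end{displaymath}
As $g\notin O_{1}$, we have $g_{0}\le\frac12$ and $g_{0}+g_{1}\le0$. The
first condition gives $t=4g_{1}/(2-3g_{0})$, and then
\begin{displaymath}
\langle U,gD\rangle
=\frac{4(g_{0}+g_{1})-6(g_{0}^{2}+g_{1}^{2})}{2-3g_{0}}\le0.
\end{displaymath}
This contradiction completes the proof of \eqref{it:vertex}.

Finally, suppose that $T$ has a flip on a circuit $Z$ of fixed vertices. It
restricts to a flip of the triangulation of the base. As in
Lemma~\ref{lem:wall}, $Z$ is the circuit of two adjacent triangles of the
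base which have the same link in $T$, that is, which are joined to the same
inner vertex. By \eqref{eq:shell}, each triangle of the base is joined to
some $e_{l}$, and those joined to $e_{l}$ are
\begin{displaymath}
\{o,w_{l},w_{l+1}\},\qquad\{w_{l},w_{l+1},x_{l}\},\qquad
\{w_{l},x_{l-1},x_{l}\}.
\end{displaymath}
The first and the third are not adjacent. The first two give
$Z^{+}=\{o,x_{l}\}$ and $Z^{-}=\{w_{l}\}$, but $w_{l-1}$ is in the link of
$\{o,w_{l}\}$ and not in that of $\{w_{l},x_{l}\}$. The last two give
$Z^{+}=\{w_{l+1},x_{l-1},x_{l}\}$ and $Z^{-}=\{w_{l}\}$, but
$\{w_{l},w_{l+1},x_{l-1}\}$ is not a face. Hence there is no such flip.
\end{proof}

\begin{thm}\label{thm:main}
For every $d\ge4$, there is a finite set $A\subset\Z^{d}$, affinely
spanning $\R^{d}$, that has more than one triangulation and has a
triangulation without flips. In particular, its flip graph is disconnected.
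\end{thm}

\begin{proof}
For $d=4$, apply Theorem~\ref{thm:sweep} to the page of
Proposition~\ref{prop:page} and clear denominators. The triangulation $\cT$
uses the interior points of $A$, and there is another triangulation that
uses only the vertices of $\conv(A)$. To raise the dimension by one, add a
point outside the affine span of $A$. It belongs to every maximal simplex
and to no circuit, so the flip graph does not change.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The four-dimensional example has $49m+9$ points. We have not
estimated how large $m$ must be.
\item Case (a) of Lemma~\ref{lem:transversal} uses that the two steps are
coplanar. Therefore our proof does not apply to a perturbation of $A$ into
general position.
\item The same construction cannot work in dimension three. Each triangle
serves for at most one edge in Definition~\ref{def:lock}\eqref{it:edge},
whereas a finite simplicial complex in the plane with at least one edge has
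more edges than triangles.
\end{enumerate}
\end{rem}

\section{Fans and toric varieties}

Circuits, walls and flips are defined for simplicial fans in the same way,
using linear dependences among the generators of the rays. Let $\cT$ be the
four-dimensional triangulation constructed above, and write
$\hat p=(p,1)\in\R^{5}$ for $p\in A$. The cones over the faces of $\cT$
form a rational simplicial fan $\Sigma_{0}$ without flips. The origin is
interior to $P$. Hence, adding the cones spanned by $q=(0,0,-1)\in
\C\times\R^{2}\times\R$ and the boundary cones of $\Sigma_{0}$, we obtain a
complete rational simplicial fan $\Sigma$.

\begin{prop}\label{prop:complete}
For $\delta$ small enough, the fan $\Sigma$ has no flips.
\end{prop}

\begin{proof}
As in Lemma~\ref{lem:wall}, a flip is on the circuit of a wall. For a wall
of $\Sigma_{0}$, it would restrict to a flip of $\Sigma_{0}$. There are
three kinds of new walls.

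The cone over a facet \eqref{eq:facets} separates $q$ from a vector
$\hat p$, where $p$ lies over $e_{l+1}$. Since $\eta_{e_{l+1}}\ne0$ and
$\delta$ is small, the first coordinate of $p$ is a real combination of
$\omega_{k}$ and $\omega_{k+1}$ with coefficients of opposite signs. Hence
one of $\hat c^{k},\hat c^{k+1}$ belongs to $Z^{+}$. Removing it from $Z$
leaves a set that contains both $q$ and $\hat p$, and so it is not a face.

The walls that contain $q$ have dependences of the form
\begin{displaymath}
\mu\hat c^{k-1}+\mu'\hat c^{k+1}+(\mu+\mu'-1)q=\hat c^{k}
\qquad\text{or}\qquad
\hat x_{l-1}+\hat x_{l+1}+2q=0.
\end{displaymath}
Here $\mu,\mu'>0$ and $\mu+\mu'>1$, because the $\omega_{k}$ are nearby
vertices of a convex polygon around the origin. In both cases $q\in Z^{+}$,
and $Z\setminus\{q\}$ is not a face.
\end{proof}

Let $X$ be the toric variety, over any field, of a simplicial fan with
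convex support of full dimension. The numerical class of the invariant
curve attached to a wall is identified with a positive multiple of the
dependence of that wall \cite[\S~6.4]{CLS}. By an \emph{elementary
birational contraction} of $X$ we mean a proper birational toric morphism
$X\to Y$, not an isomorphism, such that the classes of the contracted
curves lie on one ray. Extremal divisorial contractions are of this kind,
and so are the small contractions with which toric flips, flops and
antiflips begin. The following fact is essentially due to M.~Reid
\cite{Reid}. We include a proof because $X$ need not be projective.

\begin{lem}\label{lem:reid}
If $X$ has an elementary birational contraction, then its fan has a flip.
\end{lem}

\begin{proof}
The fan of $X$ refines that of $Y$, and all the walls that cross the
interior of a maximal cone of $Y$ have the same circuit $(Z^{+},Z^{-})$.
Let $\sigma$ be a maximal cone of $Y$ that is subdivided. Each maximal cone
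of the subdivision has the form $(Z\setminus\{z\})\cup\rho$, with
$z\in Z^{+}$ and $\rho\cap Z=\emptyset$, and $\rho$ does not change across
a wall. So $\sigma=\cone(Z\cup\rho)$, the cone $\cone(Z)$ is a face of
$\sigma$, and all the elements $z\in Z^{+}$ occur.

The cone spanned by $Z^{-}$ meets the relative interior of $\cone(Z)$.
Hence any maximal cone of $X$ containing $Z^{-}$ lies in a cone of $Y$ that
contains $Z$, which is therefore subdivided as above. It follows that the
faces $Z\setminus\{z\}$, for $z\in Z^{+}$, have the same link.
\end{proof}

\begin{thm}\label{thm:toric}
There is a complete non-projective $\Q$-factorial toric variety of
dimension five that has no elementary birational contraction. In
particular, it cannot be made projective by a sequence of toric flips,
flops, antiflips and extremal divisorial contractions.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:complete} and Lemma~\ref{lem:reid}, the toric
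variety of $\Sigma$ has no elementary birational contraction. If it were
projective, a strictly convex support function on $\Sigma$ would show that
$\cT$ is regular. Then $\cT$ would have at least $\#A-5>0$ flips
\cite[Chapter~7]{GKZ}, contrary to Theorem~\ref{thm:sweep}.
\end{proof}

\begin{thebibliography}{San00b}

\bibitem[BS11]{BS}
J.~I. Burgos Gil and M.~Sombra, \emph{When do the recession cones of a
polyhedral complex form a fan?}, Discrete Comput. Geom. \textbf{46} (2011),
789--798; arXiv:1008.2608.

\bibitem[CLS11]{CLS}
D.~A. Cox, J.~B. Little and H.~K. Schenck, \emph{Toric varieties}, Grad.
Stud. Math., vol.~124, Amer. Math. Soc., 2011.

\bibitem[DRS10]{DRS}
J.~A. De~Loera, J.~Rambau and F.~Santos, \emph{Triangulations. Structures
for algorithms and applications}, Algorithms Comput. Math., vol.~25,
Springer, 2010.

\bibitem[GKZ94]{GKZ}
I.~M. Gelfand, M.~M. Kapranov and A.~V. Zelevinsky, \emph{Discriminants,
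resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Law72]{Lawson}
C.~L. Lawson, \emph{Transforming triangulations}, Discrete Math. \textbf{3}
(1972), 365--372.

\bibitem[Liu18]{Liu}
G.~Liu, \emph{A zonotope and a product of two simplices with disconnected
flip graphs}, Discrete Comput. Geom. \textbf{59} (2018), 810--842.

\bibitem[Rei83]{Reid}
M.~Reid, \emph{Decomposition of toric morphisms}, Arithmetic and geometry,
Vol.~II, Progr. Math., vol.~36, Birkh\"auser, 1983, pp.~395--418.

\bibitem[San00a]{SantosFew}
F.~Santos, \emph{Triangulations with very few geometric bistellar
neighbors}, Discrete Comput. Geom. \textbf{23} (2000), 15--33.

\bibitem[San00b]{SantosSix}
F.~Santos, \emph{A point set whose space of triangulations is
disconnected}, J. Amer. Math. Soc. \textbf{13} (2000), 611--637.

\bibitem[San05]{SantosFive}
F.~Santos, \emph{Non-connected toric Hilbert schemes}, Math. Ann.
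\textbf{332} (2005), 645--665.

\bibitem[San06]{SantosICM}
F.~Santos, \emph{Geometric bistellar flips: the setting, the context and a
construction}, International Congress of Mathematicians, Vol.~III, Eur.
Math. Soc., 2006, pp.~931--962.

\end{thebibliography}

\end{document}
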